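\documentclass[11pt,oneside]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[equation]{Definition}
\newtheorem{Ex}[equation]{Example}
\newtheorem{Rmk}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\e}{\epsilon}
\newcommand{\G}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\R}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bH}{\mathbb H}
\newcommand{\bP}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cX}{\mathcal X}
\newcommand{\F}{\mathcal F}
\newcommand{\ba}{\backslash}
\newcommand{\hull}{\operatorname{hull}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Dense orbits of circles on the sphere]
{Dense orbits of circles on the sphere and Kleinian groups}
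\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For an arbitrary geometrically finite Kleinian group, we show that a circle whose orbit is not dense meets the limit set in the limit set of its own stabilizer, up to a set of dimension zero. For connected limit sets this yields an exact criterion for density. We also answer a question of McMullen, Mohammadi and Oh on geodesic planes in quasifuchsian manifolds.
\end{abstract}

\maketitle

\section{Introduction}

The group $G=\operatorname{PSL}_2(\bC)$ acts on the sphere $\mathbb S^2=\bC\cup\{\infty\}$, and hence on the space $\cC$ of all circles in $\mathbb S^2$. Let $\G<G$ be a Kleinian group, i.e., a torsion-free discrete subgroup, with limit set $\La=\La(\G)$.

For $\G$ geometrically finite, Oh and Shah \cite{OS} counted the visible circles in an orbit $\G(C)$, assuming in particular that the orbit is locally finite, or equivalently closed in $\cC$. Behind this hypothesis lies the question (see \cite[Sec.~1.2]{OhICM})
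\begin{equation*}\text{\it What is the closure of the orbit of an arbitrary circle?}\end{equation*}

Let $\cC_\La$ be the set of circles meeting $\La$. We call a family of circles {\it dense} if its closure contains $\cC_\La$. For a lattice, every orbit is closed or dense, by Ratner \cite{Ratner} and Shah \cite{Shah}. In infinite volume this dichotomy can fail \cite[App.~A]{MMO1}. We prove a substitute for it which holds for every geometrically finite group and every circle.

\begin{Def}
The {\it Assouad dimension} $\dim_A E$ of $E\subset\mathbb S^2$ is the infimum of those $s>0$ for which the part of $E$ in any ball of radius $R$ is covered by $O((R/r)^s)$ balls of radius $r$, uniformly in $0<r<R$.
\end{Def}

It dominates the box dimension and the Hausdorff dimension $\dim_H$. We write $\G_C$ for the stabilizer of $C$ in $\G$, so that $\La(\G_C)\subset C\cap\La$.

\begin{Thm}\label{main}
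Let $\G$ be a geometrically finite Kleinian group and $C$ any circle. If $\G(C)$ is not dense, then
$$\dim_A(I\cap\La)=0\quad\text{for every closed arc } I\subset C-\La(\G_C).$$
In particular, $(C\cap \La)-\La(\G_C)$ has Hausdorff dimension zero.
\end{Thm}

When $\La$ is connected there is a converse, and the possible dimensions have a gap.

\begin{Thm}\label{crit}
Let $\G$ be non-elementary and geometrically finite, with $\La$ connected and not a circle. Let $C$ be a circle whose stabilizer is trivial or generated by a loxodromic element. Then the following are equivalent:
\begin{enumerate}
\item $\G(C)$ is dense;
\item $\dim_A(C\cap\La)>0$;
\item $\dim_A(C\cap\La)\ge\dim_H\La-1$.
\end{enumerate}
\end{Thm}

For convex cocompact $\G$, the hypothesis on $C$ excludes only countably many circles. We also obtain a statement on sequences of orbits.

\begin{Thm}\label{seq}
Let $\G$ be convex cocompact, and let $C_1,C_2,\dots$ be circles in distinct $\G$-orbits with $\inf_j\dim_A(C_j\cap\La)>0$. Then $\bigcup_j\G(C_j)$ is dense.
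\end{Thm}

The closest earlier results concern groups whose limit set is a Sierpinski curve. For these, the orbit of a circle separating $\La$ is closed or dense in the space of separating circles. This is due to McMullen, Mohammadi and Oh \cite{MMO1,MMO2} in the convex cocompact case, and to Benoist and Oh \cite{BO} in the geometrically finite case; see \cite{Miller,OhCrit} for recent refinements. Their proofs obtain recurrence of unipotent flows from a Cantor set in $C\cap\La$ which is thick at {\it every} scale. A set of positive dimension need not contain such a Cantor set, nor need its blow-ups.

Let $M^*$ be the interior of the convex core of $M=\G\ba\bH^3$, and let $P^*$ be the intersection of $M^*$ with the image of the plane $\hull(C)$. The quasifuchsian counterexamples of \cite{MMO1} have $|C\cap\La|=2$. The introduction of \cite{MMO2} ends by asking whether, in a quasifuchsian manifold, $P^*$ is closed or dense in $M^*$ whenever $|C\cap\La|>2$. The answer is no. Thus the exceptional set in Theorem \ref{main} does occur, and dimension cannot be replaced in Theorem \ref{crit} by the condition $|C\cap\La|>2$.

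\begin{Thm}\label{counter}
There are a convex cocompact quasifuchsian group and a circle $C$ with $|C\cap\La|=4$ such that $P^*$ is neither closed nor dense in $M^*$. There is another such example in which $\dim_H(C\cap\La)>0$.
\end{Thm}

\begin{Rmk}\label{general}
Theorem \ref{main} has a version with no finiteness assumption. For any Kleinian group, let $\La_b$ be the set of endpoints of the geodesic rays which are bounded in $M$. We show that if $\G(C)$ is not dense, then $(C\cap\La_b)-\La(\G_C)$ has Hausdorff dimension zero.
\end{Rmk}

\begin{Ex}
\begin{enumerate}
\item Let $\G$ be geometrically finite, and let $\mathcal P$ be a packing of circles contained in $\La$ and bounding disjoint open disks. As in \cite{OS}, let $N_T(\mathcal P,E)$ count the circles in $\mathcal P$ of spherical curvature less than $T$ which meet $E$. A ball of radius $1/T$ meets a bounded number of them. Hence, for any circle $C$, either $\G(C)$ is dense, or
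$$N_T(\mathcal P,I)=O(T^\e)$$
for every $\e>0$ and every closed arc $I\subset C-\La(\G_C)$.

\item Let $\La$ be the Apollonian gasket and $\G<\operatorname{PSL}_2(\mathbb Z[i])$ a torsion-free subgroup of finite index in its symmetry group. This case lies outside \cite{MMO2,BO}, and closed orbits need not be isolated \cite{Zhang}. If $\G_C$ is non-elementary, then $C$ is defined by an integral Hermitian form, so $\G(C)$ is closed. Therefore {\it every circle meeting the gasket in positive Hausdorff dimension has a closed or dense orbit}. We do not decide whether the same holds for the remaining separating circles.
\end{enumerate}
\end{Ex}

We study the circles in an orbit closure that are tangent to a given one at a given point. Polynomial divergence of unipotent orbits produces symmetries of this family, as in Margulis \cite{Margulis} and \cite{MMO1,MMO2}. The minimal sets used there are not available to us. We replace them by Lusin sets for a stationary process, obtained by magnifying $C\cap\La$ in the manner of Furstenberg \cite{Furstenberg}. The choice of scales in Lemma \ref{drift} comes from the low entropy method of Lindenstrauss \cite{Lindenstrauss} and Einsiedler--Katok--Lindenstrauss \cite{EKL}. Proposition \ref{pairs} is in the spirit of the theorem of Blanchard, Host and Ruette \cite{BHR} on asymptotic pairs. Lemma \ref{sweep} and the second case of Theorem \ref{isol} adapt arguments from \cite{MMO1,MMO2}.

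\section{Preliminaries and families of tangent circles}\label{prelim}

We use the upper half space model of $\bH^3$, with base point $o$ at height one above $0$. Define elements of $G$ by
$$n_z(w)=w+z,\qquad a_\lambda(w)=\lambda w,\qquad n_c^-(w)=\frac{w}{cw+1},$$
and put $u_t=n_t$ and $v_s=n_{is}$ for $t,s\in\R$. Then $a_r^{-1}n_za_r=n_{z/r}$, $a_r^{-1}n^-_ca_r=n^-_{rc}$, and
\begin{equation}\label{bruhat}
n_c^-u_x=n_{x/(1+cx)}\,a_{(1+cx)^{-2}}\,n^-_{c/(1+cx)} .
\end{equation}
Let $H=\operatorname{PSL}_2(\R)$. For $g\in G$, let $C_g=g(\R\cup\{\infty\})$, and let $[g]$ be the class of $g$ in $\G\ba G$.

If $\La$ lies in a circle, Theorems \ref{main} and \ref{seq} and Remark \ref{general} are trivial, so we assume that it does not. Through section \ref{cusp} we fix a closed $\G$-invariant set $\cX\subset\cC$ which is {\it not dense}. Geometric finiteness is not used before section \ref{cusp}.

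\begin{Def}
Put $X=\{[g]:C_g\in\cX\}$, and for $y\in\G\ba G$ put
$$S(y)=\{s\in\R: yv_s\in X\}.$$
\end{Def}
Thus $S([g])$ lists the circles of $\cX$ tangent to $C_g$ at $g(\infty)$. As $X$ is $H$-invariant,
\begin{equation}\label{equiv}
S(yu_t)=S(y),\qquad S(ya_r)=r^{-1}S(y)\ \ (r>0),\qquad S(yv_s)=S(y)-s .
\end{equation}
As $X$ is closed, the conditions $y_j\to y$, $s_j\in S(y_j)$ and $s_j\to s$ imply $s\in S(y)$. In particular $S$ is a Borel map to the compact metrizable space of closed subsets of $\R$ with the Chabauty topology. A {\it Lusin set} is a compact subset of $X$ on which $S$ is continuous. The following is now immediate.

\begin{Lem}\label{limit}
Let $w_j\to w$ in a Lusin set and $\ell_j\to\ell$ in $G$. If $S(w_j\ell_j)\supset S(w_j)$ for all $j$, then $S(w\ell)\supset S(w)$.
\end{Lem}

For a real polynomial $p(x)=\alpha x^2+\beta x+\kappa$ with $4\alpha\kappa<1+\beta^2$, let $C(p)$ be the circle
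$$\Im z=\alpha|z|^2+\beta\Re z+\kappa .$$
The map $p\mapsto C(p)$ is a chart of $\cC$ near $\R\cup\{\infty\}$, and a constant $s$ gives the circle $C_{v_s}$. Substitution shows that
\begin{equation}\label{zoom}
(u_ta_r)^{-1}C(p)=C(p^{t,r}),\quad\text{where}\quad p^{t,r}(x)=\alpha r x^2+p'(t)x+\frac{p(t)}r .
\end{equation}

We use two known density theorems.
\begin{itemize}
\item[(F)] If $g(\infty)$ is a loxodromic fixed point of $\G$, then the closure of $\{[g]n_z:z\in\bC\}$ is $\{[g']:g'(\infty)\in\La\}$ (Ferte \cite{Ferte}; see also \cite[Sec.~4]{MMO1}). This uses that $\La$ lies in no circle.
\item[(H)] Let $\Delta<H$ be discrete and non-elementary. If $h\in H$ and $h(\infty)$ is a hyperbolic fixed point of $\Delta$, then the closure of $\{\Delta hu_t:t\in\R\}$ contains $\Delta ha_r$ for all $r>0$ (Hedlund; see \cite[Ch.~V]{DalBo}).
\end{itemize}

\begin{Lem}\label{sweep}
If $S([g])$ contains an open interval $J$, then $g(\{z:\Im z\in J\})$ is disjoint from $\La$. In particular, $S(y)\ne\R$ for all $y$.
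\end{Lem}
\begin{proof}
Otherwise $g(z_0)$ is a loxodromic fixed point for some $z_0$ with $\Im z_0\in J$. As $r\to0$, the points $[g]n_{z_0}a_r$ accumulate at a frame $y$ over the corresponding closed geodesic. For each $z\in\bC$ and small $r$, we have $[g]n_{z_0}a_rn_z=[g]n_{z_0+rz}a_r\in X$. Hence $yn_z\in X$ for all $z$, and $\cX$ is dense by (F), a contradiction.
\end{proof}

\begin{Lem}\label{stab}
Suppose that $C_{g_j}=C$ for all $j$ and that $g_jo\to\xi\in C$. Suppose also that for some $\gamma_j\in\G$, the sequence $\gamma_jg_j$ is bounded and $\gamma_jC$ is independent of $j$. Then $\xi\in\La(\G_C)$.
\end{Lem}
\begin{proof}
We have $\gamma_j^{-1}\gamma_1\in\G_C$, and $d(\gamma_j^{-1}\gamma_1o,g_jo)$ is bounded.
\end{proof}

\section{Magnifying a slice of the limit set}

For $d\in\{0,1\}$, let $\phi_d=u_{d/2}a_{1/2}$, which is the map $z\mapsto(z+d)/2$.

\begin{Def}
A {\it scene} is a pair $([g],E)$, where $[g]\in X$ and $E\subset[0,1]$ is a non-empty compact set with $g(E)\subset\La$. Each word $\phi=\phi_{d_1}\cdots\phi_{d_L}$ with $\phi([0,1])\cap E\ne\emptyset$ determines a {\it descendant} of depth $L$, namely the scene $([g\phi],\phi^{-1}(E)\cap[0,1])$.
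\end{Def}

Compactify $X$ by one point $*$, fixed by both $\phi_d$, and give the sets $E$ the Hausdorff topology. Let $\mathcal Z$ be the closure of the set of scenes. It is compact, and its points $(y,E)$ with $y\ne *$ are scenes.

By a {\it process} we mean an ergodic shift-invariant probability measure $\bP$ on the sequences $\omega=(y_n,E_n,d_n)_{n\in\mathbb Z}$ in $\mathcal Z\times\{0,1\}$ which satisfy
\begin{equation}\label{path}
y_n=y_{n-1}\phi_{d_n}\quad\text{and}\quad \phi_{d_n}(E_n)\subset E_{n-1}.
\end{equation}
Let $\sigma$ be the shift and $\F_n$ the $\sigma$-algebra of the coordinates with index at most $n$. The {\it entropy} $h$ of the process is the conditional entropy of $d_1$ given $\F_0$, in bits.

\begin{Prop}\label{exist}
Let $h_0>0$ and $L_j\to\infty$. Let $(y^j,E^j)$ be scenes such that $E^j$ meets at least $2^{h_0L_j}$ dyadic subintervals of $[0,1]$ of length $2^{-L_j}$. Then there is a process of positive entropy for which, almost surely, $(y_0,E_0)$ is a limit of descendants of $(y^j,E^j)$, with both $j$ and the depth tending to infinity.
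\end{Prop}
\begin{proof}
Choose one of these dyadic intervals uniformly at random. Let $d_1,\dots,d_{L_j}$ be its digits and $(y_n,E_n)$ the corresponding descendants, and give all other coordinates fixed values. Shift this random sequence by a uniformly random integer in $[\sqrt{L_j},L_j)$, and let $\bP$ be a weak limit of the resulting laws. It is shift-invariant and satisfies the closed conditions \eqref{path}. On its support, $(y_0,E_0)$ is a limit of the required kind.

The entropy of $\bP$ is the infimum of the expectations of $-\log_2q(d_1)$, where $q$ is a positive probability vector on $\{0,1\}$ depending continuously on the coordinates with index at most $0$. At stage $j$, the coordinates with index at most $n$ are functions of $d_1,\dots,d_n$. So for the $n$-th shift, this expectation is at least the conditional entropy of $d_{n+1}$ given $d_1,\dots,d_n$. Over our range of $n$, these entropies add up to at least $h_0L_j-\sqrt{L_j}-1$. Thus $\bP$ has entropy at least $h_0$.

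Invariant events are $\F_0$-measurable modulo null sets, so this entropy is the average of those of the ergodic components. A suitable component is the required process.
\end{proof}

Fix a process of entropy $h>0$. By \eqref{path}, the point $\tau_n=\sum_{k\ge1}2^{-k}d_{n+k}$ lies in $E_n$. Let $\nu_0(\omega)$ be the conditional law of $\tau_0$ given $\F_0$, and put $\nu_n(\omega)=\nu_0(\sigma^n\omega)$. Let $Q_L(\omega)$ be the conditional probability, given $\F_0$, of the word $d_1(\omega)\cdots d_L(\omega)$.

\begin{Lem}\label{diffuse}
Almost surely, $Q_L\le2^{-3hL/4}$ for all large $L$. Consequently $\nu_0$ has no atoms and $E_0$ is uncountable.
\end{Lem}
\begin{proof}
Let $\pi_k$ be the conditional probability of the digit $d_k(\omega)$ given $\F_{k-1}$. The ratio $Q_L/(\pi_1\cdots\pi_L)$ is a non-negative supermartingale, so it is almost surely bounded. By the ergodic theorem, $\pi_1\cdots\pi_L=2^{-(h+o(1))L}$. The second assertion follows since a real number has at most two binary expansions.
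\end{proof}

The event $y_0=*$ is invariant. In sections \ref{dyn} and \ref{iso} we assume that it has probability zero. We then put $z_n=y_nu_{\tau_n}$, so that
$$z_n=z_0a_{2^{-n}}\quad\text{and}\quad S(z_n)=S(y_n).$$
The law $\mu$ of $z_0$ is an ergodic $a_{1/2}$-invariant probability measure on $X$.

\section{Asymptotic pairs and polynomial drift}\label{dyn}

\begin{Prop}\label{pairs}
For $\mu$-almost every $z$, there is a complex number $c\ne0$ with $S(zn_c^-)\supset S(z)$.
\end{Prop}
\begin{proof}
The set of such $z$ is analytic and $a_{1/2}$-invariant, so it is null or conull. Suppose that it is null. Fix $0<\theta<1/10$ with
$$\theta(\log(1/\theta)+72)<(h\log2)/2 ,$$
and choose a Lusin set $K$ in its complement with $\mu(K)>1-\theta/2$. Let $\mathcal U$ be a neighborhood of the identity such that $g\mapsto zg$ is injective on $\mathcal U$ for all $z\in K$, and $u_t\notin\mathcal U$ for $|t|\ge1$. The set
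$$B=\{n_\zeta a_\lambda:|\zeta|<\eta,\ |\lambda-1|<\eta\}$$
satisfies $a_r^{-1}Ba_r\subset B$ for $r\ge1$. If $\eta>0$ is small, then for all $b,b'\in B$:
\begin{itemize}
\item[(a)] $u_t$ and $b^{-1}n_c^-b'$ lie in $\mathcal U$ whenever $|t|,|c|\le\eta$;
\item[(b)] $S(zb^{-1}n_c^-b')\ne S(z)$ whenever $z\in K$ and $1\le|c|\le2$.
\end{itemize}
Here (b) follows from Lemma \ref{limit} and compactness.

For large $L$, the following event has probability at least $1/2$: we have $Q_L\le2^{-3hL/4}$, the points $z_0$ and $z_L$ lie in $K$, and $z_k\notin K$ for at most $\theta L$ integers $k\in[0,L]$. Fix a past for which its conditional probability is at least $1/2$, and let $y$ be the corresponding value of $y_0$. Then at least $2^{3hL/4-1}$ dyadic intervals of length $2^{-L}$ contain a value of $\tau_0$ realizing the event.

Cover $K$ by finitely many open sets $w\{n_c^-:|c|<1\}B$. By the pigeonhole principle, we obtain $N\gg2^{3hL/4}$ such values $t_1,\dots,t_N$ and one $w$ with $2^{-L}\le|t_i-t_j|\le\eta$ for $i\ne j$, and
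$$w_i:=yu_{t_i}a_{2^{-L}}=wn^-_{c_i}b_i,\qquad |c_i|<1,\quad b_i\in B .$$
Implied constants are independent of $L$. Put $g_{ij}=b_i^{-1}n^-_{c_j-c_i}b_j$, so that $w_j=w_ig_{ij}$.

The points $c_i$ are $\eta2^{-L}$-separated. Indeed, otherwise some $g_{ij}$ with $i\ne j$ and its conjugate $g'=a_{2^L}^{-1}g_{ij}a_{2^L}$ both lie in $\mathcal U$, by (a). Since $yu_{t_i}g'=yu_{t_j}$ and $yu_{t_i}\in K$, this gives $g'=u_{t_j-t_i}$. But then $g_{ij}=u_{2^L(t_j-t_i)}\notin\mathcal U$.

Let $N_k(i)$ be the number of $j$ with $|c_j-c_i|<2^{-k}$, and let $R_k(i)=N_{k-1}(i)/N_k(i)$. Then $N_{-1}(i)=N$ and $N_L(i)=O(1)$. By \eqref{equiv}, the set $S(w_ia_{2^k})$ does not depend on $i$. Hence (b) shows that $R_k(i)=1$ whenever $k\ge0$ and $w_ia_{2^k}\in K$. So for each $i$, we have $R_k(i)>1$ for at most $\theta L$ integers $k\in[0,L]$.

A disk of radius $2^{1-k}$ is covered by $36$ sets of diameter less than $2^{-k}$, and therefore
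$$\sum_iR_k(i)=\sum_j\ \sum_{i:\,|c_i-c_j|<2^{1-k}}\frac1{N_k(i)}\le36N .$$
Applying $\log R\le\log(1/\theta)+\theta R$ to the terms with $R_k(i)>1$, we get
$$\log N\le O(1)+\frac1N\sum_{i}\sum_{k=0}^L\log R_k(i)\le O(1)+\theta L(\log(1/\theta)+72).$$
This contradicts $N\gg2^{3hL/4}$ for large $L$.
\end{proof}

\begin{Lem}\label{drift}
Let $K\subset X$ be compact with $\mu(K)>1-10^{-4}$. There is an event $\mathcal G$ of positive probability with the following property. Let $\e>0$, let $\omega_j\in\mathcal G$, and let $p_j(x)=\alpha_jx^2+\beta_jx+\kappa_j$ be non-constant real polynomials tending to $0$. Then, along a subsequence, there are $t_j\in\R$ and $r_j>0$ such that
$$z_0(\omega_j)u_{t_j}a_{r_j}\in K,\qquad \alpha_j(|t_j|+r_j)\to0,$$
and $p_j^{t_j,r_j}$ converges to a constant $s$ with $0<|s|\le2\e$.
\end{Lem}
\begin{proof}
Let $\mathcal A$ be the event that
$$\nu_{-k}\{\tau:y_{-k}u_\tau a_{2^{-k}}\notin K\}\le1/4\quad\text{for all }k\ge0 .$$
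The left side is $\bP(z_0\notin K\mid\F_{-k})$, so Doob's inequality gives $\bP(\mathcal A)>1-4\cdot10^{-4}$. Let $\mathcal B$ be the event that $\nu_0$ gives mass at most $1/8$ to every interval of length $\rho$. By Lemma \ref{diffuse}, we can fix $\rho>0$ with $\bP(\mathcal B)>1-10^{-4}$. Let $\mathcal G$ be the event that
$$\#\{0\le k\le L:\sigma^{-k}\omega\notin\mathcal A\cap\mathcal B\}\le(L+1)/100\quad\text{for all }L\ge0.$$
The maximal ergodic inequality gives $\bP(\mathcal G)\ge0.95$.

Take $j$ large and drop it from the notation. Put
$$A(n)=\max(|\alpha|4^n,|\beta|2^n),\qquad m(n)=\lceil\log_2(A(n)/\e)\rceil ,$$
and let $n_0$ be the least $n$ with $A(n)\ge\e$. Then $n_0\to\infty$ with $j$, and we have $0\le m(n_0)\le2$ and $m(n+1)-m(n)\in\{1,2\}$. So $m$ maps the integers of $[n_0,1.1n_0]$, of which there are more than $n_0/10$, injectively into $[0,0.2n_0+2]$. As $\omega\in\mathcal G$, one of these integers $n$, together with $m=m(n)$, satisfies
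$$\sigma^{-n}\omega\in\mathcal B\quad\text{and}\quad\sigma^{-m}\omega\in\mathcal A.$$
Moreover $n-m\to\infty$.

For $\tau\in[0,1]$, put $t=2^n(\tau-\tau_{-n})$ and $r=2^m$. Then $z_0u_ta_r=y_{-n}u_\tau a_{2^{m-n}}$, and this point lies in $K$ outside a set of $\tau$ of $\nu_{-n}$-mass at most $1/4$. By Lagrange interpolation, there is $c_0=c_0(\rho)>0$ such that $|p(t)|<c_0A(n)$ cannot hold for three values of $\tau$ at mutual distance at least $\rho$. This inequality is thus confined to two intervals of length $\rho$, of total mass at most $1/4$. Choose $\tau$ outside both exceptional sets. Then
$$c_0\e/2\le|p(t)|/r\le2\e+|\kappa|\quad\text{and}\quad |p'(t)|+|\alpha|(|t|+r)\le5\e2^{m-n}.$$
The lemma follows from the formula for $p^{t,r}$ in \eqref{zoom}.
\end{proof}

\begin{Prop}\label{half}
For $\mu$-almost every $z$, either $S(z)=\{0\}$, or $S(z)$ contains one of the half-lines $[0,\infty)$ and $(-\infty,0]$.
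\end{Prop}
\begin{proof}
Suppose not. By ergodicity, both alternatives fail almost everywhere. The infimum and the supremum of $S(z)\cap(0,\infty)$ are doubled by $z\mapsto za_{1/2}$. By Poincar\'e recurrence, this set is therefore almost surely empty or accumulates at both $0$ and $\infty$. The same holds on the negative side. So there is a Lusin set $K$ with $\mu(K)>1-10^{-4}$ such that for all $w\in K$, the set $S(w)$ contains neither half-line, and
\begin{equation}\label{accum}
\text{$S(w)$ accumulates at both ends of at least one of the half-lines.}
\end{equation}

Let $\mathcal G$ be given by Lemma \ref{drift}. Almost every $\omega$ has the following properties:
\begin{itemize}
\item $S(z_0n_c^-)\supset S(z_0)$ for some $c\ne0$;
\item $\sigma^k\omega\in\mathcal G$ for infinitely many $k>0$;
\item $\nu_0$ has no atoms, and $\tau_0$ lies in its support;
\item for $\nu_0$-almost every $\tau$, we have $y_0u_\tau a_{2^{-k}}\in K$ for infinitely many $k>0$.
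\end{itemize}
Fix such $\omega$ and $c$.

{\it Case 1: $c$ is real.} There are arbitrarily small $t=\tau-\tau_0\ne0$ for which $z_0u_ta_{r}\in K$ along a sequence $r\to0$. Let $w_t\in K$ be a limit of these points. Put $x=t/(1-ct)$ and $\lambda_t=(1-ct)^2$. By \eqref{bruhat},
$$z_0n_c^-u_xa_r=z_0u_ta_r\cdot a_{\lambda_t}n^-_{rc(1-ct)} .$$
By \eqref{equiv} and Lemma \ref{limit}, we get $S(w_ta_{\lambda_t})\supset S(w_t)$, that is, $\lambda_tS(w_t)\subset S(w_t)$.

Now let $t\to0$ along a sequence such that $w_t\to w\in K$ and $\lambda_t-1\ne0$ has constant sign. Taking powers of $\lambda_t$ and using the continuity of $S$ on $K$, we find that $\lambda S(w)\subset S(w)$ either for all $\lambda>1$ or for all $0<\lambda<1$. By \eqref{accum}, $S(w)$ contains one of the half-lines, a contradiction.

{\it Case 2: $c$ is not real.} Choose $k_j\to\infty$ with $\omega_j=\sigma^{k_j}\omega\in\mathcal G$, and put $c_j=2^{-k_j}c$. Then $S(z_{k_j}n^-_{c_j})\supset S(z_{k_j})$. Given $\e>0$, apply Lemma \ref{drift} to $p_j(x)=-(\Im c_j)x^2$. Along a subsequence, the points $w_j=z_{k_j}u_{t_j}a_{r_j}\in K$ converge to some $w_\e$, and
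$$|c_j|(|t_j|+r_j)\to0,\qquad p_j(t_j)/r_j\to s,\qquad0<|s|\le2\e .$$

By the intermediate value theorem, there is a real $x_j=t_j(1+o(1))$ such that $x_j/(1+c_jx_j)$ has real part $t_j$. Its imaginary part is
$$-\frac{(\Im c_j)x_j^2}{|1+c_jx_j|^2}=p_j(t_j)(1+o(1)).$$
So \eqref{bruhat} gives $z_{k_j}n^-_{c_j}u_{x_j}a_{r_j}=w_j\ell_j$ with $\ell_j\to v_s$. By \eqref{equiv} and Lemma \ref{limit}, we get $S(w_\e)+s\subset S(w_\e)$, so $S(w_\e)$ contains $0,s,2s,\dots$. If $w\in K$ is a limit of $w_\e$ as $\e\to0$, then $S(w)$ contains one of the half-lines, again a contradiction.
\end{proof}

\section{Isolation of scenes of positive entropy}\label{iso}

\begin{Def}
A scene $([g],E)$ is {\it rigid} if, for every sequence of scenes $([g_j],E_j)$ with $g_j\to g$ and $E_j\to E$, we have $C_{g_j}=C_g$ for all large $j$.
\end{Def}

\begin{Thm}\label{isol}
For a process of positive entropy with $y_0\ne*$ almost surely, the scene $(y_0,E_0)$ is rigid with positive probability.
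\end{Thm}
\begin{proof}
By Proposition \ref{half} and ergodicity, there are two cases.

{\it Case 1: $S(z_0)=\{0\}$ almost surely.} Apply Lemma \ref{drift} to a compact set $K$ on which $S=\{0\}$. Take $\omega\in\mathcal G$ with $S(z_0)=\{0\}$, and write $z_0=[g]$. As $y_0$ and $z_0$ determine the same circle, it suffices to show that $C_g$ is isolated in $\cX$.

If it is not, then $gC(p_j)\in\cX$ for some non-zero $p_j\to0$. These polynomials are non-constant, since $S(z_0)=\{0\}$. Lemma \ref{drift} with $\omega_j=\omega$, together with \eqref{zoom}, now gives $w\in K$ and $s\ne0$ with $s\in S(w)$. This is a contradiction.

{\it Case 2: $S(z_0)\supset[0,\infty)$ almost surely.} (The other half-line is symmetric.) Write $y_0=[g]$ and $C=C_g$. By Lemma \ref{sweep},
\begin{equation}\label{side}
g(\{\Im z>0\})\cap\La=\emptyset .
\end{equation}
As $g(E_0)\subset C\cap\La$ is infinite, $\hull(C)$ supports a two-dimensional face of $\hull(\La)$. In the Klein model $\hull(\La)$ is a convex body, so it has only countably many such faces. Hence $y_0$ almost surely lies in the image of one of countably many compact subsets of $G$, on each of which $g\mapsto C_g$ is constant. By Poincar\'e recurrence, $y_n$ lies in that same image for infinitely many $n>0$. Lemma \ref{stab} gives $g(\tau_0)\in\La(\G_C)$.

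Since $(y_0,E_0)$ is $\F_0$-measurable and $\nu_0$ has no atoms, it follows that almost surely
\begin{equation}\label{many}
g(t)\in\La(\G_C)\quad\text{for uncountably many }t\in E_0 .
\end{equation}
In particular $\Delta=\G\cap gHg^{-1}$, which has index at most two in $\G_C$, is non-elementary.

We show that \eqref{side} and \eqref{many} imply rigidity. Otherwise there are scenes $([g_j],E_j')$ with $g_j\to g$ and $E_j'\to E_0$, such that $C_{g_j}=gC(p_j)$ with $0\ne p_j\to0$. We may assume that $p_j/\|p_j\|\to p\ne0$. Each $t\in E_0$ is a limit of points $\zeta_j\in C(p_j)\cap g^{-1}(\La)$. By \eqref{side}, $\Im\zeta_j\le0$, so for large $j$,
$$p_j(\Re\zeta_j)=\Im\zeta_j\,(1-\alpha_j\Im\zeta_j)\le0,$$
where $\alpha_j$ is the coefficient of $x^2$ in $p_j$. Thus $p\le0$ on $E_0$. As $p$ has at most two zeros, \eqref{many} gives $t\in\R$ with $p(t)<0$ and $g(t)\in\La(\Delta)$. After moving $t$ slightly, we may assume that $g(t)$ is a hyperbolic fixed point of $\Delta$.

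Put $r_j=|p_j(t)|$. Then $r_j\to0$ and $p_j^{t,r_j}\to-1$. Modulo $\Delta$, the elements $gu_ta_{r_j}$ accumulate at some $g'\in gH$ for which $g'(\infty)$ is a hyperbolic fixed point of $\Delta$. By \eqref{zoom}, $-1\in S([g'])$. By (H) and \eqref{equiv}, $-1\in S([g']a_r)$ for every $r>0$, and so $S([g'])\supset(-\infty,0)$. Lemma \ref{sweep} now shows that the second disk bounded by $C$ also misses $\La$. Hence $\La\subset C$, a contradiction.
\end{proof}

\section{Circles in a cusp}\label{cusp}

In this section $\G$ is geometrically finite. We recall the following from \cite{Bowditch}. There is a $\G$-invariant family of disjoint horoballs, one at each parabolic fixed point, which forms finitely many orbits. A sequence within bounded distance of $\hull(\La)$ which diverges in $M$ goes arbitrarily deep into these horoballs. If a parabolic fixed point $q$ is moved to $\infty$, its stabilizer becomes a group of translations of rank one or two. In rank one, $\La-\{q\}$ lies in a strip parallel to the translations.

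We fix such a coordinate for one point of each orbit and transport it by $\G$. We call the result {\it the coordinate at $q$}; it is defined up to translation.

\begin{Lem}\label{bounded}
Let $L$ be a circle which bounds an open disk $D$ disjoint from $\La$, and which is invariant under a parabolic element of $\G$ fixing $q_0$. If $L-\{q_0\}$ meets $\La$, then it meets $\La_b$.
\end{Lem}
\begin{proof}
If $\G_L$ is non-elementary, take a loxodromic fixed point of $\G_L$. Otherwise, let $\xi\ne q_0$ be any point of $L\cap\La$. It suffices to bound, uniformly in the parabolic fixed point $q\ne q_0$, the height of the geodesic from $q_0$ to $\xi$ in the coordinate at $q$.

Let $z\mapsto z+b$ be a non-trivial translation in $\G$ in this coordinate. The points $q_0\pm b$ lie in $\La$, and hence outside $D$. If $D$ were a half-plane, the translation would therefore preserve $L$, making $\G_L$ non-elementary. Since $q\notin D$, the set $D$ is thus a Euclidean disk, say with center $\zeta$. Now $q_0\pm b\notin D$ gives $|\Re((q_0-\zeta)\bar b)|\le|b|^2/2$, and the same holds with $\xi$ in place of $q_0$. Hence
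$$|\Re((q_0-\xi)\bar b)|\le|b|^2 .$$
In rank two, we apply this to two independent translations. In rank one, we also use that $q_0$ and $\xi$ lie in the strip. In both cases $|q_0-\xi|$ is uniformly bounded.
\end{proof}

\begin{Prop}\label{exits}
There is $R>0$ with the following property. Suppose that $C\in\cX$ contains three points of $\La-\{q\}$ at mutual distance at least $R$ in the coordinate at a parabolic fixed point $q$. Then $\G_C$ contains a parabolic element fixing $q$.
\end{Prop}
\begin{proof}
Otherwise there are counterexamples $C_j\in\cX$ with $R\to\infty$, all at one point $q=\infty$. Their Euclidean curvatures $\kappa_j$ tend to zero.

Suppose that $q$ has rank two, and call a direction irrational if no non-trivial translation in $\G$ is parallel to it. If some $C_j$ is a line, its direction is irrational. If none is, choose points of $C_j$ where the tangent has a fixed irrational direction, and translate them into a compact set by $\G$. A limit of the translated circles is a line. In either case $\cX$ contains a line of irrational direction, and hence all lines parallel to it. This contradicts Lemma \ref{sweep}.

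Suppose now that the stabilizer of $q$ is generated by $z\mapsto z+1$. Let $W$ be the smallest closed horizontal strip containing $\La-\{\infty\}$. By periodicity, both of its boundary lines meet $\La-\{\infty\}$. The set $C_j\cap W$ has at most two components, so one of them is an arc $I_j$ whose length tends to infinity. Since $\kappa_j\to0$ and $W$ has finite width, the slope of $I_j$ tends uniformly to zero. After passing to a subsequence and possibly reflecting the picture in $\R$, we may assume that $I_j$ is the graph of a convex function.

As $C_j$ is not a horizontal line, $I_j$ has an endpoint $\zeta_j$ on the upper boundary line $L$ of $W$. The absolute slope $\theta_j>0$ at $\zeta_j$ is the largest on $I_j$, so $\kappa_j\cdot\operatorname{length}(I_j)\le2\theta_j$. We can therefore choose $k_j\to\infty$ with
$$r_j:=k_j\theta_j\to0\quad\text{and}\quad k_j\kappa_j/\theta_j\to0 .$$
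At horizontal displacement $x=O(k_j)$ from $\zeta_j$, the height of $C_j$ above $L$ is
$$\pm\theta_jx+O(\kappa_jk_j^2)=\pm\theta_jx+o(r_j),$$
and its slope is $o(1)$.

By Lemma \ref{bounded}, there is a point $\xi\in L\cap\La_b$ other than $\infty$. For every $s\in\R$, some integer translate $C_j'\in\cX$ of $C_j$ passes through $\xi+i(s+o(1))r_j$ with slope $o(1)$. Hence $(n_\xi a_{r_j})^{-1}C_j'$ converges to the line $\Im z=s$. Since $\xi\in\La_b$, the points $[n_\xi a_{r_j}]$ have an accumulation point $y$. Then $S(y)=\R$, contradicting Lemma \ref{sweep}.
\end{proof}

\section{Proofs of Theorems \ref{main}, \ref{crit} and \ref{seq}}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\cX$ be the closure of $\G(C)$. Write $I=g([0,1])$ and $E=g^{-1}(I\cap\La)$, and suppose that $\dim_AE>0$. Then suitable descendants of $([g],E)$ satisfy the hypothesis of Proposition \ref{exist}. For the resulting process, almost surely $E_0$ is uncountable and $(y_0,E_0)$ is a limit of descendants $([g_j],E_j')$ of $([g],E)$ of depth tending to infinity. Here $C_{g_j}=C$, and along a subsequence $g_jo\to\xi\in I$. We show that $\xi\in\La(\G_C)$ for a suitable outcome, which is a contradiction.

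If $y_0\ne*$ almost surely, Theorem \ref{isol} allows us to take $(y_0,E_0)$ rigid. Choose $\gamma_j\in\G$ such that $\gamma_jg_j$ converges. Then $\gamma_jC$ is eventually constant, and Lemma \ref{stab} applies.

Otherwise $y_0=*$ almost surely. For large $j$, the set $E_j'$ contains four points whose mutual distances are bounded below. So $g_jo$ stays within bounded distance of $\hull(\La)$, and lies ever deeper in horoballs based at parabolic fixed points $q_j$. In the coordinate at $q_j$, we have $g_j=n_{\zeta_j}a_{R_j}k_j$, where $k_j$ is a rotation of the sphere and $R_j\to\infty$. At least three of the four points thus have finite images, whose mutual distances tend to infinity. By Proposition \ref{exits}, $q_j\in\La(\G_C)$ for large $j$. Since the horoballs are disjoint and $g_jo\to\xi$, we have $q_j\to\xi$. Hence $\xi\in\La(\G_C)$.
\end{proof}

For Remark \ref{general}, note that $\La_b$ is the union of the compact sets $\La_k$ of endpoints of those rays from $o$ which stay within distance $k$ of $\G o$. Run the same proof with $E=g^{-1}(I\cap\La_k)$. All descendants lie over a compact subset of $X$, so the case $y_0=*$ does not occur.

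\begin{proof}[Proof of Theorem \ref{crit}]
By \cite{BJ}, the limit set of a finitely generated Kleinian group is totally disconnected, or is a circle, or has Hausdorff dimension greater than one. So (3) implies (2).

If $\G_C$ is trivial, Theorem \ref{main} shows that (2) implies (1). If $\G_C$ is loxodromic, we may take its generator to be $a_\lambda$. Suppose that $\G(C)$ is not dense. By Theorem \ref{main}, $(C\cap\La)-\{0,\infty\}$ is the union of the sets $\lambda^nF$, $n\in\mathbb Z$, where $F\subset\bC-\{0\}$ is compact and $\dim_AF=0$. Outside the balls of radius $r$ about $0$ and $\infty$, a ball of radius $R$ meets $O(1+\log(R/r))$ of these sets. Hence $\dim_A(C\cap\La)=0$.

Assume (1), and let $1<\delta<\dim_H\La$. For small $r$, there are at least $r^{-\delta}$ points $\xi_i\in\La$ which are $4r$-separated in the spherical metric. Since $\La$ is connected, each $\xi_i$ is joined to a point $\eta_i$ at distance $r$ by a continuum in $\La\cap\overline B(\xi_i,r)$. A random great circle separates $\xi_i$ from $\eta_i$ with probability $r/\pi$. So some great circle strictly separates at least $r^{1-\delta}/\pi$ of these pairs. It meets $\La$, so by (1) some $\gamma(C)$ separates the same pairs. Thus $\gamma(C\cap\La)$ contains at least $r^{1-\delta}/\pi$ points which are $2r$-separated.

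Write $\gamma^{-1}=k'a_\lambda k$, with $k$ and $k'$ rotations of the sphere. All but $O(1)$ of our points lie in $O(\log(1/r))$ annuli $\{2^n\le|k(z)|\le2^{n+1}\}$. On each annulus, $\gamma^{-1}$ multiplies distances by a constant, up to a bounded factor. Hence $C\cap\La$ contains a set of $\gg r^{1-\delta}/\log(1/r)$ points whose diameter is $O(1/r)$ times their least mutual distance. Therefore $\dim_A(C\cap\La)\ge\delta-1$, which proves (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{seq}]
Suppose that the closure $\cX$ of $\bigcup_j\G(C_j)$ is not dense. Apply Proposition \ref{exist} with the $j$-th scene chosen on $C_j$. As $E_0$ has more than one point, the frames of the descendants converging to $(y_0,E_0)$ stay within bounded distance of the compact convex core. So $y_0\ne*$. By Theorem \ref{isol}, infinitely many $C_j$ lie in a single $\G$-orbit, a contradiction.
\end{proof}

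\section{Proof of Theorem \ref{counter}}

We use the classical groups generated by inversions in a necklace of circles. Take a simple closed polygon in $\bC$ with sides of length one, whose non-consecutive vertices are at distance greater than $\sqrt2$. Put a closed disk of radius $1/\sqrt2$ at each vertex. Consecutive boundary circles are orthogonal, and all other pairs of disks are disjoint.

By Poincar\'e's theorem, the inversions in these circles generate a convex cocompact group $\G_0$, isomorphic to the reflection group of a right-angled hyperbolic polygon. The region $\mathcal D$ above the hemispheres is a fundamental polyhedron. The limit set $\La$ lies in the union of the interiors of the disks, and meets each of them. Any torsion-free orientation preserving normal subgroup $\G<\G_0$ of finite index is quasifuchsian.

Choose the polygon to meet the band $|\Re z|\le10$ in exactly four horizontal segments, at heights $0,10,20,30$. Join these outside the band by long, slowly turning chains of edges. Such chains are flexible, so the vertices on each segment can be shifted horizontally as we wish. Let $C$ be the imaginary axis. We call a segment {\it centered} if it has a vertex on $C$. Then $C$ meets just one disk of that segment, and is preserved by the corresponding inversion.

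To describe a second position, use a coordinate in which the vertices of the segment are integers $k$, with disks $D_k$ and inversions $\iota_k$. On the real axis, $\iota_k(x)=k+\frac1{2(x-k)}$. Put $J_k=[k-\frac15,k+\frac15]$. Then $J_k$ meets no disk other than $D_k$, and
$$\iota_0(J_3)\subset J_0,\qquad \iota_3(J_0)\subset J_3 .$$
So $\iota_0\iota_3$ has fixed points $\xi\in J_0$ and $\xi'\in J_3$, which are exchanged by both inversions. We call the segment {\it shifted} if $C$ passes through $\xi$.

For a shifted segment, put $C_0=C$, $C_1=\iota_0C_0$, $C_2=\iota_3C_1$, $C_3=\iota_0C_2$, and so on. For $n\ge1$, the circle $C_n$ has a diameter with one end in $J_0$ and the other in $J_3$. It therefore meets only the disks $D_0$ and $D_3$, and its images under $\iota_0$ and $\iota_3$ are $C_{n-1}$ and $C_{n+1}$ in some order. It follows that $C\cap\La\cap D_0$ lies in each of the disks $\iota_0D_3,\ \iota_0\iota_3D_0,\dots$, and so equals $\{\xi\}$.

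If all four segments are shifted, then $|C\cap\La|=4$. If one is shifted and three are centered, then $\G_C$ is non-elementary, so $\dim_H(C\cap\La)>0$. We show that both configurations have the required properties.

The circles $C_n$ are distinct and converge to the circle with diameter $[\xi,\xi']$. This circle separates $D_1$ from $D_{-1}$, and hence separates $\La$. Thus $\G_0(C)$ has an accumulation point in the space of separating circles, and so does $\G(C)$. By \cite[Prop.~2.4]{MMO2}, $P^*$ is closed in $M^*$ exactly when there is no such accumulation point. So $P^*$ is not closed.

Let $\mathcal E$ consist of $C$ and the circles $C_n$ of all shifted segments. Whenever a member of $\mathcal E$ meets a circle of the necklace, its inverse in that circle again belongs to $\mathcal E$. Following a path in $\hull(C)$ from tile to tile, we see that $\gamma^{-1}C\in\mathcal E$ whenever $\gamma\mathcal D$ meets $\hull(C)$. The image of $\hull(C)$ in $\G_0\ba\bH^3=\mathcal D$ therefore lies over the band $|\Re z|\le4$.

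On the other hand, a geodesic joining two limit points near $\Re z=9$, on different segments, passes through the interior of $\mathcal D$ away from this band. As $\La$ is not a circle, $\hull(\La)$ is the closure of its interior. Hence $P^*$ misses a non-empty open subset of $M^*$. \qed

\end{document}
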